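\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{#1:}}
\newcommand{\done}{\hfill$\square$\medskip}
\begin{document}

\begin{center}
{\large\textbf{Convex bodies with bounded lattice point discrepancy}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that in every dimension $d\ge 6$ there is a centrally symmetric convex body $K$ such that $\#(tK\cap\Z^d)=\vol(K)t^d+O(1)$ for all real $t>0$. Such bodies are dense among the symmetric convex bodies. They can be chosen with positive curvature and with a $C^s$ boundary for any $2\le s<\frac{(d-1)^2}{2d}$. On the other hand, if $s\ge2$ and $s>\frac{d^2-1}{2d}$, then the error term of every positively curved $C^s$ body is $\Omega(t^{(d-1)/2})$. In even dimensions this determines all classes $C^k$, $k\ge2$, in which a positively curved body can have a bounded error. The construction alternates local corrections with random perturbations, and is controlled by Rogers' mean value formula.
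\end{abstract}

\section{Introduction}

The lattice point discrepancy of a convex body $K\subset\R^d$, $d\ge2$, is
\[ R_K(t)=\#(tK\cap\Z^d)-\vol(K)t^d , \]
where $t>0$ is a real variable. This function jumps by integers, so the best estimate one could hope for is $R_K(t)=O(1)$. We ask how close a convex body can come to it.

The smallest known error terms belong to irrational polytopes. Hardy and Littlewood \cite{HL} counted the lattice points in a right triangle with a quadratic irrational slope by a polynomial in $t$, with an error $O(\log t)$, and showed that this order cannot be lowered. Borda \cite{Borda} found polynomial main terms for a class of algebraic cross-polytopes and simplices in any dimension, with an error $O(t^{\frac{(d-1)(d-2)}{2d-3}+\varepsilon})$. Skriganov \cite{Sk26} recently reduced the error for these simplices to $O(t^\varepsilon)$. Earlier he had obtained very small errors for typical rotations of any polytope \cite{Sk98}, and proved in \cite{Sk94} that
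\begin{equation}\label{skr}
R_K(t)=O\left(\log^{d-1}t\right)
\end{equation}
for certain parallelepipeds attached to totally real number fields. For the sharp metric theory of polygons see Aggarwal and Gorodnik \cite{AG}. As far as we know, no convex body was known to have a smaller discrepancy than \eqref{skr}.

Curvature is usually an obstruction to such estimates. \textbf{Hardy's theorem} states that $R_K(t)=\Omega(t^{1/2})$ for the disc, and Jarn\'{\i}k extended this to planar bodies with a $C^2$ boundary of positive curvature. \textbf{Hlawka's theorem} \cite{Hlawka} gives
\begin{equation}\label{omega}
R_K(t)=\Omega\left(t^{\frac{d-1}{2}}\right)
\end{equation}
for all sufficiently smooth bodies of positive curvature with the origin in their interior. Nowak \cite{Nowak} improved this by a power of $\log t$. These results are surveyed in \cite{IKKN}.

We shall see that in high dimensions \eqref{omega} depends on the smoothness in an essential way. With about $d/2$ derivatives it is true. With one derivative fewer there are positively curved bodies, as close to the ball as we please, whose discrepancy is bounded.

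\section{Main results}

\subsection{Statement of the problem}

For a real $s\ge2$ let $\mathcal K^s$ be the class of convex bodies in $\R^d$ which contain the origin in their interior and have a $C^s$ boundary of everywhere positive Gaussian curvature. For $s\notin\Z$ we mean the H\"older class. A body is \emph{symmetric} if $K=-K$.

Let $K$ be symmetric, and let $\|\cdot\|_K$ be the norm with unit ball $K$. Denote by $v_1(K)\le v_2(K)\le\cdots$ the numbers
\[ \tfrac12\vol(K)\,\|x\|_K^d , \]
where $\pm x$ runs over the pairs of primitive lattice vectors. A bounded discrepancy follows once these numbers are, essentially, the integers free of $d$th powers.

\begin{prop}\label{reduction}
Let $q_1<q_2<\cdots$ be the positive integers not divisible by the $d$th power of any prime. Suppose that
\begin{equation}\label{target}
v_n(K)=q_n \text{ for all large } n,\qquad \sum_{n}\left(v_n(K)^{-1/d}-q_n^{-1/d}\right)=0 .
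\end{equation}
Then $R_K(t)=O(1)$.
\end{prop}

\pf{Proof} With $v=\frac12\vol(K)t^d$ we have
\[ \#(tK\cap\Z^d)=1+2\sum_n\left\lfloor (v/v_n(K))^{1/d}\right\rfloor . \]
Every positive integer is uniquely of the form $k^dq_n$, so $\sum_n\lfloor(v/q_n)^{1/d}\rfloor=\lfloor v\rfloor$. The two sums differ in a bounded number of terms, and by \eqref{target} their difference is $O(1)$. \done

Our problem is thus to prescribe the values of a norm at all but finitely many primitive vectors. Section \ref{sec:var} contains the variance estimates needed for this. The main results are in Section \ref{sec:main}, some remarks in Section \ref{sec:concl}, and the proofs in Section \ref{sec:proofs}.

\subsection{Variance estimates for a random lattice}\label{sec:var}

Let $d\ge6$. Fix a symmetric body $K_0$ with a $C^\infty$ boundary of positive curvature, and write $|y|=\|y\|_{K_0}$. Let $\PP$ be the space of lines through the origin with the angular metric, let $B(z,r)$ be its closed balls, and let $\hat y\in\PP$ be the direction of $y\ne0$. A continuous function $\psi:\PP\to\R$ defines a perturbed body by
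\[ \ell_\psi(y)=\log|y|+\psi(\hat y),\qquad K_\psi=\{0\}\cup\{y\neq0 : \ell_\psi(y)\le0\} . \]

Let $L=g\Z^d$, where $g$ is distributed by Haar measure on a fixed small compact neighborhood $\mathcal U$ of the identity in $\mathrm{SL}_d(\R)$. Let $L^*$ be the set of primitive vectors of $L$, and let $\varphi_\sigma$ be the centered Gaussian density of variance $\sigma^2$, where $0<\sigma<1$.

\begin{definition}
For $\tau\in\R$ and a bounded measurable $\phi:\PP\to\R$ let
\begin{align*}
\Delta_\psi(\tau)&=\#(L^*\cap e^\tau K_\psi)-\frac{\vol(K_\psi)}{\zeta(d)}e^{d\tau},\qquad S_\sigma[\psi]=\varphi_\sigma*\Delta_\psi,\\
D_\sigma[\psi,\phi](\tau)&=\sum_{y\in L^*}\phi(\hat y)\varphi_\sigma(\tau-\ell_\psi(y))-\frac1{\zeta(d)}\int_{\R^d}\phi(\hat y)\varphi_\sigma(\tau-\ell_\psi(y))\dd y .
\end{align*}
For $x\in L^*$ let $D^x_\sigma[\psi,\phi]$ be the last expression without the terms $y=\pm x$.
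\end{definition}

Thus $D_\sigma$ is the derivative of the smoothed discrepancy with respect to the body:
\begin{equation}\label{deriv}
\frac{\partial}{\partial b}S_\sigma[\psi+b\phi]=-D_\sigma[\psi+b\phi,\phi] .
\end{equation}
Fix a small $\kappa>0$. For functions of $\tau$ we use the norm
\[ \|f\|^2=\int_\R|f(\tau)|^2e^{-d\tau-\kappa|\tau|}\dd\tau . \]
Adding a constant $h$ to $\psi$ translates $S_\sigma$ and $D_\sigma$ by $h$, and so changes their norms by a factor $e^{O(|h|)}$. Finally, put
\[ V(r,\sigma,X)=\left(\frac{r^{d-1}}{\sigma}+\frac{r^{d-2}}{X}\right)^{1/2}. \]

\begin{prop}\label{variance}
Let $\psi$, $\phi$ and $\Phi$ be nonrandom functions.
\begin{itemize}
\item[(i)] We have $\E\|S_\sigma[0]\|^2\ll1$ and $\E\|D_\sigma[\psi,\phi]\|^2\ll e^{d\|\psi\|_\infty}\sigma^{-1}\int_\PP\phi^2$.
\item[(ii)] Let $r$ be small, and let $0\le\Phi\le1$ be supported in $B(z,3r)$. Suppose that on this ball $|\psi|\ll1$, and that $|\partial^k\Phi|\ll_k r^{-k}$ and $|\partial^k\psi|\ll_k r^{1-k}$ for all $k\ge1$. Then for every $X>0$
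\[ \E\sum_{\substack{x\in L^*,\ |x|\le X\\ \hat x\in B(z,r)}}\|D^x_\sigma[\psi,\Phi]\|^2\ll X^dr^{d-1}(r\sigma)^{-\kappa}\,V(r,\sigma,X)^2 . \]
\end{itemize}
\end{prop}

Part (ii) measures the side effect on all other lattice points when the boundary is moved near the direction of a single lattice vector $x$.

\subsection{Statement of the main results}\label{sec:main}

\begin{thm}\label{prescribe}
Let $d\ge6$ and $2\le s_0<\frac{(d-1)^2}{2d}$. Let $(q_n)$ be any nondecreasing sequence of positive reals with $q_n=\zeta(d)n+O(n^{1/d})$. Then every symmetric body $K_0$ with a $C^\infty$ boundary of positive curvature is a $C^{s_0}$ limit of symmetric bodies $K\in\mathcal K^{s_0}$ which satisfy \eqref{target}.
\end{thm}

The integers free of $d$th powers satisfy $q_n=\zeta(d)n+O(n^{1/d})$. Proposition \ref{reduction} therefore gives our main result.

\begin{thm}\label{bounded}
Let $d\ge6$ and $2\le s<\frac{(d-1)^2}{2d}$. There are symmetric bodies $K\in\mathcal K^s$ such that
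\[ \#(tK\cap\Z^d)=\vol(K)t^d+O(1)\qquad\text{for all real } t>0 . \]
They can be found arbitrarily $C^s$ close to any symmetric body with a $C^\infty$ boundary of positive curvature. \done
\end{thm}

A little more smoothness restores the classical lower bound.

\begin{thm}\label{rigid}
Let $d\ge2$, $s\ge2$ and $s>\frac{d^2-1}{2d}$. For every $K\in\mathcal K^s$ and all large $T$ we have
\[ \frac1T\int_T^{2T}|R_K(t)|\dd t\gg_K T^{\frac{d-1}{2}} . \]
\end{thm}

\subsection{Conclusions}\label{sec:concl}

\begin{enumerate}
\item Let $k\ge2$ be an integer. If $k\le\frac d2-1$, then $\mathcal K^k$ contains bodies with bounded discrepancy. If $k\ge\frac d2$, then every body in $\mathcal K^k$ satisfies \eqref{omega}. For even $d$ this covers every $k$. For odd $d$ the single value $k=\frac{d-1}{2}$ is left open. In particular, $C^2$ examples of positive curvature exist for $d\ge6$ and do not exist for $d\le4$, while we do not decide $d=5$.

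\item Smooth bodies of positive curvature are dense in the Hausdorff metric. Hence for $d\ge6$ every symmetric convex body, for instance a cross-polytope of \cite{Borda}, is a limit of bodies with bounded discrepancy.

\item We expect that $\frac{d^2-1}{2d}$ is the true threshold, for the following heuristic reason. The directions of the lattice vectors of length about $T$ are typically $T^{-d/(d-1)}$ apart. A $C^s$ perturbation of this width can move one vector past $T^{d-sd/(d-1)}$ others. This exceeds $T^{(d-1)/2}$ exactly when $s<\frac{d^2-1}{2d}$.

\item The proof of Theorem \ref{prescribe} is probabilistic and gives no explicit example. Fitting a convex boundary to the lattice goes back to Jarn\'{\i}k \cite{Jarnik}, who used it to make the discrepancy large. Rogers' formula was applied to counting problems by Schmidt \cite{Schmidt}. Successive corrections on finer and finer scales are familiar from Nash's work \cite{Nash} on isometric embeddings. The proof of Theorem \ref{rigid} follows the classical plan of isolating one frequency of $R_K$; what is new there is the treatment of limited smoothness.
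\end{enumerate}

\section{Proofs}\label{sec:proofs}

Until the proof of Theorem \ref{rigid} we write $T=e^\tau$.

\pf{Proof of Proposition \ref{variance}} The law of $L$ is at most a constant multiple of the Haar probability measure on unimodular lattices. For the latter, \textbf{Rogers' formula} (\cite{Rogers}, see also \cite[Theorem 2.1]{SS}) states the following when $d\ge4$.
\begin{itemize}
\item The mean of the sum of a nonnegative function over the linearly independent $k$-tuples of lattice vectors, $k\le3$, equals its integral.
\item The mean square of $\sum_{y\in L\setminus\{0\}}f(y)-\int f$ is $\ll\int f^2$.
\item The mean of the sum of $F(x,y,y')\ge0$ over the lattice triples of rank $2$ with $x\ne0$ and $y,y'\notin\R x$ equals
\[ \sum_{q\ge1,\ a\ne0,\ c}q^{-d}\iint F\left(x,y,\frac{ay+cx}{q}\right)\dd x\dd y , \]
where the integers $q,a,c$ satisfy $\gcd(q,a,c)=1$.
\end{itemize}

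Define $\tilde S$, $\tilde D$ and $\tilde D^x$ like $S$, $D$ and $D^x$, but without the factor $1/\zeta(d)$, and summing over $L\setminus\{0\}$, or over $L\setminus\R x$ in the last case. Then $D(\tau)=\sum_k\mu(k)\tilde D(\tau-\log k)$, and likewise for the other two. Translation by $\log k$ has norm at most $k^{-(d-\kappa)/2}$, so it is enough to prove the estimates for $\tilde S$, $\tilde D$ and $\tilde D^x$. Part (i) follows by integrating the mean square bound over $\tau$.

For (ii) let $f(y)=\Phi(\hat y)\varphi_\sigma(\tau-\ell_\psi(y))$, so that $\int f\ll r^{d-1}T^d$. Let $\hat x\in B(z,r)$. A line $u\mapsto y+ux$ meets the double cone over $B(z,3r)$ in at most two half-lines. On each of them $\ell_\psi$ is monotone, with a derivative of size $\asymp|x|e^{-\ell_\psi}$. Hence $f$ is majorized there by a unimodal function with maximum $\ll1/\sigma$ and integral $\ll T/|x|$, which gives
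\begin{equation}\label{line}
\sum_{c\in\Z}f(y+cx/q)\ll q\left(\frac1\sigma+\frac T{|x|}\right).
\end{equation}
Expand the square in the Haar mean of $\sum_x|\tilde D^x(\tau)|^2$, now allowing imprimitive $x$. All terms cancel except for the triples of rank $2$. By \eqref{line}, for given $x$, $q$ and $a$ these contribute
\[ q^{-d}\sum_c\int f(y)f\left(\frac{ay+cx}{q}\right)\dd y\ll q^{1-d}\left(\frac1\sigma+\frac{T}{|x|}\right)r^{d-1}T^d . \]
The substitution $y'=(ay+cx)/q$ gives the same bound with $|a|$ in place of $q$. Since $\sum_{q,a}\max(q,|a|)^{1-d}<\infty$, integration over $x$ yields
\[ \E\sum_x|\tilde D^x(\tau)|^2\ll X^dr^{d-1}\left(\frac1\sigma+\frac TX\right)r^{d-1}T^d . \]
This suffices in the range $T\le T_1=\min(r,\sigma)^{-1-\kappa}$.

For $T>T_1$ the derivatives of $f$ of order $M$ have $L^1$ norm $\ll_M T^d(T\min(r,\sigma))^{-M}$, which is $\ll1$ for a large $M$. Poisson summation gives $\sum_{y\in L}f(y)-\int f\ll1$. Removing the multiples of $x$ by \eqref{line}, we get $\tilde D^x(\tau)\ll1/\sigma+T/|x|$. As $|x|\gg1$, this range contributes $\ll r^{d-1}(1/\sigma+T_1/|x|)$ to $\|\tilde D^x\|^2$. Summing over $x$ and taking the mean finishes the proof. \done

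\pf{Proof of Theorem \ref{prescribe}} We construct random functions $\psi_1=0,\psi_2,\dots$ converging in $C^{s_0}$. Each step has three parts. The \emph{correction} moves individual lattice vectors so as to cancel the smoothed discrepancy. The \emph{noise} converts this into control of the discrepancy at a finer resolution. The \emph{pinning} moves the shortest vectors to their prescribed values.

\medskip\noindent\textit{Parameters.} Choose $0<\eta<\frac1{100}$ such that
\[ s=\frac{(d-1)^2}{2d(1+2\eta)}>s_0,\qquad\text{and put}\quad\beta=\frac{1+\eta}{d-1} . \]
We shall use the inequalities
\begin{equation}\label{exponents}
\begin{gathered}
\frac{d-1}{s}\ge2+4\eta,\qquad \frac{d-2}{s}\ge2+3\eta-\frac2{(d-1)^2},\\
\frac{d-1}{2s}\ge d\beta+\eta,\qquad \frac1s>2\beta .
\end{gathered}
\end{equation}
Next choose $\kappa$ small in terms of $d$ and $\eta$, then a small $\varepsilon_0$, then a small $\sigma_1$, and finally a large $\tau_*$. Implied constants never depend on $\sigma_1$, $\tau_*$, $L$ or the step $j$. Let
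\[ \sigma_{j+1}=\sigma_j^{1+\kappa},\qquad \tau_j=\max\left(\beta\log\frac1{\sigma_j},\ \left(1+\frac\kappa2\right)^j\tau_*\right),\qquad r_i=10^{-i},\qquad a_i=r_i^s . \]
Let $i_j$ be the largest $i$ with $a_i\ge\sigma_j^{1-4\kappa}$, and put $p_j=r_{i_j}$ and $\delta_j=\sigma_j^{-\kappa}p_j$.

Within step $j$ we write $\sigma,p,\delta$ for $\sigma_j,p_j,\delta_j$. The notation $A\lesssim B$ means $A\ll\sigma^{-C\kappa}B$, with $C$ depending only on $d$. Note that $\sigma\le p$ and $\delta^{d-1}\le\sigma^2$. Moreover, for any fixed $C$ and a small enough $\sigma_1$,
\begin{equation}\label{few}
\left(C\log\frac1{\sigma_j}\right)^{3j}\le\sigma_j^{-\kappa}\qquad\text{for all } j .
\end{equation}

\medskip\noindent\textit{Building blocks.} Let $Z_i$ be a maximal $r_i$-separated subset of $\PP$. For $z\in Z_i$ fix a function $0\le\Phi_{i,z}\le1$ which is supported in $B(z,3r_i)$, equals $1$ on $B(z,2r_i)$, and satisfies $|\partial^k\Phi_{i,z}|\ll_kr_i^{-k}$. For a vector $x$ let $\Phi_{i,x}=\Phi_{i,z}$, with $z$ nearest to $\hat x$. This function equals $1$ on $B(\hat x,r_i)$ and is supported in $B(\hat x,4r_i)$. In particular, $\Phi_{i,x}=1$ on the support of $\Phi_{i',x}$ for $i'>i$.

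A \emph{spike} at $\pm x$ of index $i$, radius $r_i$ and height $b$, where $|b|\le a_i$, is the function
\[ (b+\xi)\Phi_{i,x}-\xi\,\Phi_{i+1,x} , \]
where $\xi$ is a new independent random variable, uniform on $[-a_i,a_i]$. We call the two summands \emph{terms} of index $i$ and $i+1$. The spike takes the exact value $b$ at $\hat x$, although both of its coefficients are random.

For each $j$ divide $\PP$ into cells $c$, by projecting a grid of mesh $\asymp\delta_j$ on the surface of the cube $[-1,1]^d$. Mollify the characteristic functions of the cells at scale $p_j$, and normalize them to get functions $\phi_{j,c}$ with
\[ \sum_c\phi_{j,c}^2=1,\qquad |\partial^k\phi_{j,c}|\ll_kp_j^{-k} . \]
They are locally constant outside the $p_j$-neighborhood of the cell boundaries.

\begin{definition}
Let $\rho(y)=\varepsilon_0|y|^{-\frac d{d-1}-\kappa}$. A vector $x\in L^*$ is \emph{good} if the following conditions hold for all $k\ge1$ and $i\ge i_1$.
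\begin{itemize}
\item[(G1)] $\dist(\hat x,\hat y)>\rho(y)$ for all $y\in L^*\setminus\{\pm x\}$ with $|y|\le|x|$.
\item[(G2)] Every $\phi_{k,c}$ is constant on $B(\hat x,4p_k)$.
\item[(G3)] $\displaystyle\int_{|b|\le a_i^{1-\kappa}}\|D^x_{\sigma_k}[b\Phi_{i,x},\Phi_{i,x}]\|\dd b\le a_i\left(\frac{|x|}{a_i\sigma_k}\right)^{3\kappa}V(r_i,\sigma_k,|x|)$.
\item[(G4)] The sum of $|y|^{-d-\kappa}$ over all $y\in L^*\setminus\{\pm x\}$ with $\hat y\in B(\hat x,4r_i)$ is at most $(|x|/r_i)^\kappa r_i^{d-1}$.
\end{itemize}
\end{definition}

Note that goodness depends only on the lattice.

\begin{lemma}\label{good}
For almost every $L$ there is a $\tau_0$ with the following property. If $\tau\ge\tau_0$, $T^{-\kappa/4}\le h\le1$ and $\|\psi\|_{C^1}\le1$, then $\gg hT^d$ good vectors $x$ satisfy $\ell_\psi(x)\in[\tau,\tau+h)$.
\end{lemma}

\pf{Proof of Lemma \ref{good}} These inequalities define a Lipschitz shell of volume $\asymp hT^d$. By M\"obius inversion it contains $\asymp hT^d$ primitive vectors. Among them, $\ll r^{d-1}hT^d$ have their direction in a given ball of radius $r\ge1/T$.

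Condition (G1) excludes balls of radii $\rho(y)$. For each $k$, condition (G2) excludes a set covered by $\ll\sigma_k^\kappa p_k^{1-d}$ balls of radius $p_k$. The sum of the $(d-1)$st powers of all these radii is as small as we wish if $\varepsilon_0$ and $\sigma_1$ are small. Let $X$ be the power of $2$ with $X\le T<2X$. Then the balls of radius at least $1/X$ remove at most half of the primitive vectors of the shell.

Let $N(X)$ be the number of $x\in L^*$ with $|x|\asymp X$ which are removed by a smaller ball, or which violate (G3) or (G4). A smaller ball comes from a $y$ with $|y|\ge X^{1/2}$, or from a $k$ with $\sigma_k\le1/X$. By Rogers' formula these balls contribute $\ll X^{d-\kappa}$ to $\E N(X)$. With Markov's inequality, the same holds for (G4). By Proposition \ref{variance} (ii) and the inequalities of Cauchy--Schwarz and Markov, (G3) contributes $\ll X^{d-6\kappa}\sum_{i,k}(a_i\sigma_k)^{3\kappa}$. The Borel--Cantelli lemma now gives $N(X)\le X^{d-\kappa/2}=o(hT^d)$ for all large $X$. \done

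\medskip\noindent\textit{The construction.} Let $A_j=\chi_{[\tau_j,\infty)}S_{\sigma_{j+1}}[\psi_j]$. We maintain the following three properties, where $c_1>0$ is a small constant.
\begin{itemize}
\item[(I$_j$)] $\|A_j\|\le\sigma_j^{1/2-\sqrt\kappa}$.
\item[(II$_j$)] $|A_j(\tau)|\le\sigma_j^{1+\eta/4}T^d$ for all $\tau$.
\item[(III$_j$)] For every $\tau\ge\tau_j$, at least $c_1^j\sigma_{j+2}T^d$ good vectors $x$ satisfy $\ell_{\psi_j}(x)\in[\tau,\tau+\sigma_{j+2})$.
\end{itemize}

We shall always have $\|\psi_j\|_{C^1}\le1$. Since $|A_j'(\tau)|\ll T^d/\sigma_{j+1}$ for $\tau>\tau_j$, a violation of (II$_j$) at $\tau$ forces $\|A_j\|^2\gg\sigma_j^8T^{d-\kappa}$. Thus (II$_j$) follows from (I$_j$) in the range $T\ge\sigma_j^{-2}$. If $\tau_0\le\tau_*$, then Lemma \ref{good} gives both (III$_j$) and (III$_{j+1}$) in the range $T\ge\sigma_j^{-8/\kappa}$. Finally, $\|S_{\sigma_2}[0]\|<\infty$ almost surely. So for a large $\tau_*$, with probability at least $3/4$, we have $\tau_0\le\tau_*$ and all three properties for $j=1$. Otherwise the construction stops at once.

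The counting function is monotone, so (II$_j$) implies
\begin{equation}\label{unsmooth}
\Delta_{\psi_j}(\tau)\ll\sigma_jT^d\qquad(\tau\ge\tau_j+1).
\end{equation}
Let $v_n(\psi)$ denote $v_n(K_\psi)$ with respect to the lattice $L$, and let $n_j=\lceil e^{d\tau_j}\rceil$. Since $n_j^{1/d-1}\le\sigma_j$, we obtain from \eqref{unsmooth}, with a suitable constant $C$,
\begin{equation}\label{orderstat}
v_n(\psi_j)=q_n(1+O(\sigma_j))\qquad(n\ge Cn_j).
\end{equation}

Let $j_*$ be the first $j$ with $\tau_j=\beta\log(1/\sigma_j)$. This equality then holds for all $j\ge j_*$. When step $j_*$ is reached, we fix target values $w_n$ as follows. Put $w_n=v_n(\psi_{j_*})$ for $n\le n_{j_*+1}$, and $w_n=q_n$ for larger $n$. Change finitely many of the latter, each by at most $n^{1/d}$, so that
\begin{equation}\label{balance}
\sum_n\left(w_n^{-1/d}-q_n^{-1/d}\right)=0 .
\end{equation}
This is possible because $\sum n^{1/d}q_n^{-1-1/d}$ diverges. Then sort the $w_n$ in increasing order.

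Step $j$ consists of three substeps.
\begin{enumerate}
\item \emph{Correction.} Divide $[\tau_j,\infty)$ into intervals $J$ of length $\sigma_{j+2}$. Let $N_J$ be the number of good $x$ with $\ell_{\psi_j}(x)\in J$, and for these $x$ put $b_x=N_J^{-1}\int_JA_j$. At each such pair $\pm x$ add a spike of height $b_x$, whose index is the largest $i$ with $a_i\ge|b_x|+(\sigma/|x|)^d$. Denote this $a_i$ by $\alpha_x$, and the resulting function by $\psi'$.
\item \emph{Noise.} Let $\psi''=\psi'+W$, where $W=(\sigma^2-\sigma_{j+2}^2)^{1/2}\sum_cg_c\phi_{j,c}$, and the $g_c$ are new independent standard Gaussians. Stop if $\max|g_c|>\sigma^{-\kappa}$.
\item \emph{Pinning.} This substep is empty for $j<j_*+2$. Otherwise, for each $n\le n_j$, add a spike of index $i_j$ and height $\frac1d\log(w_n/v_n(\psi''))$ at the pair which gives $v_n(\psi'')$. The result is $\psi_{j+1}$.
\end{enumerate}
We also stop if one of the three properties fails for $j+1$. Every statement about step $j$ refers to the event that this step is reached, and expectations are taken over that event.

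\begin{lemma}\label{sizes}
\begin{itemize}
\item[(i)] In the correction we have $\alpha_x\le\sigma^{1+\eta/5}$ and $\alpha_x^{1+\eta}\le|x|^{-d/2-\kappa}$. Moreover,
\[ \sum_x\alpha_x^2|x|^{-\kappa}\le\sigma^{1-3\sqrt\kappa},\qquad\sum_x\alpha_x^{2+\eta}\le\sigma^{1+\eta/3} . \]
\item[(ii)] Every spike at $x$ has radius at most $10^{-3}\rho(x)$. If $x$ is pinned in step $j$, then $\dist(\hat x,\hat y)>10^3p_j$ for all $y\in L^*\setminus\{\pm x\}$ with $|y|\le e^{\tau_{j+3}}$.
\item[(iii)] The heights in the pinning are $\ll\sigma^{1-3\kappa}$, and hence admissible.
\end{itemize}
\end{lemma}

\pf{Proof of Lemma \ref{sizes}} (i) By (III$_j$) and \eqref{few} we have $N_J\ge\sigma^\kappa\sigma_{j+2}|x|^d$ for the vectors $x$ belonging to $J$. The first bound thus follows from (II$_j$). The Cauchy--Schwarz inequality gives $N_Jb_x^2\le\sigma^{-\kappa}|x|^{-d}\int_JA_j^2$. With (I$_j$) this proves the third bound, and also $b_x^2\le\sigma^{-4\sqrt\kappa}|x|^{\kappa-d}$. Since $1/\sigma\ll|x|^{d-1}$, the second bound follows. The fourth follows from the third, because $\alpha_x^\eta\le\sigma^{\eta/2}|x|^{-\kappa}$.

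(ii) A correction spike of radius $r$ has $r^{d-1}\le\alpha_x^{2+4\eta}\le\sigma^\eta|x|^{-d-\eta}$. A pinned vector has $|x|\ll e^{\tau_j}$, and $p_j\le\sigma^\kappa e^{-2\tau_{j+3}}$ by \eqref{exponents}. It remains to note that $\rho(x)\gg|x|^{-2}$ and $\dist(\hat x,\hat y)\gg(|x||y|)^{-1}$.

(iii) Let $e_n(\psi)=|\log(v_n(\psi)/w_n)|$. We show by induction that $e_n(\psi'')\ll\sigma_{j-2}^{1-\kappa}\le\sigma^{1-3\kappa}$ for $n\le n_j$. The first two substeps of step $k$ change every $e_n$ by $O(\sigma_k^{1-\kappa})$. By \eqref{orderstat} we have $e_n(\psi_{j_*})\ll\sigma_{j_*}$ for all $n$, which settles the case $j=j_*+2$.

Now let $j>j_*+2$. The pinning in a step $k<j$ changes the volume by $O(n_kp_k^{d-1})=O(\sigma_k)$. Apart from this factor, it replaces $v_n$ by $w_n$ for $n\le n_k$, and by (ii) it moves no other primitive vector with $|y|\le e^{\tau_{k+3}}$. Taking $k=j-1$ gives the claim for $n\le n_{j-1}/2$. For $n_{j-1}/4\le n\le2n_j$ we have $e_n(\psi_{j-2})\ll\sigma_{j-2}$ by \eqref{orderstat}. The pinning in step $j-2$ affects this range only through the volume. In step $j-1$ some of the $v_n$ are replaced by $w_n$, and the list is sorted again. This preserves the bound for $n_{j-1}/2<n\le n_j$. \done

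By (G1) and Lemma \ref{sizes} (ii), the directions of two spikes of the same substep are more than $10^3$ times the larger radius apart. Hence the spikes of index $i$ in one substep have a sum of $C^k$ norm $\ll r_i^{s-k}$, and only $i\ge i_j$ occurs in step $j$. Unless we stop, we also have $\|W\|_{C^k}\ll p^{s-k}$. By interpolation,
\begin{equation}\label{converge}
\|\psi_{j+1}-\psi_j\|_{C^{s_0}}\ll p_j^{s-s_0} .
\end{equation}

\medskip\noindent\textit{Fine and coarse terms.} In step $j$, call a term \emph{fine} if it sits at a good vector and has index at least $i_j$. Write the current function as
\[ \psi=\psi^\flat+\sum_{\pm x}u_x,\qquad u_x=\sum_{i\ge i_j}\xi_{i,x}\Phi_{i,x} , \]
where $u_x$ collects the fine terms at $x$. Here $|\xi_{i,x}|\ll ja_i$, so $|\xi_{i,x}|\le a_i^{1-\kappa}$. The correction adds only fine terms.

The support of a fine term at $x$ is disjoint from that of any term at $y\ne\pm x$. This follows from (G1) and Lemma \ref{sizes} (ii) if $|y|\le|x|$ or if $y$ is good. In the remaining case $y$ was pinned in a step $k\le j$, and $\dist(\hat x,\hat y)>10^3p_k$. Together with (G2), this shows that $\psi^\flat$ is constant on the support of $u_x$. Therefore, for any $\sigma'$,
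\begin{equation}\label{split}
S_{\sigma'}[\psi](\tau)=S_{\sigma'}[\psi^\flat](\tau)+\sum_{\pm x}H_x(\tau-\psi^\flat(\hat x)),\qquad H_x=S_{\sigma'}[u_x]-S_{\sigma'}[0] .
\end{equation}
We call the contribution of $\pm x$ to $H_x$ its \emph{own part}, and the rest its \emph{side part}. By \eqref{deriv}, the side part is a sum over $i$ of translates of
\[ H_{i,x}=-\int_0^{\xi_{i,x}}D^x_{\sigma'}[b\Phi_{i,x},\Phi_{i,x}]\dd b , \]
the translation being by $\sum_{i'<i}\xi_{i',x}$.

Before the pinning of step $j$, all fine terms come from corrections. Their indices satisfy $(\sigma/|x|)^d\ll a_i\lesssim\sigma$ and $a_i\le1/|x|$. In particular $a_i^{-2/(d-1)^2}\ll|x|/\sigma$. For $\sigma'\in\{\sigma_j,\dots,\sigma_{j+3}\}$ we thus get $V(r_i,\sigma',|x|)\lesssim a_i^{1+3\eta/2}\sigma^{-1/2}$ from \eqref{exponents}, and (G3) gives
\begin{equation}\label{side}
\|H_{i,x}\|\le a_i^{2+\eta}\sigma^{-1/2} .
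\end{equation}

The coarse part $\psi_j^\flat$ of $\psi_j$ satisfies $|\psi_j^\flat|\le1$ and $|\partial^k\psi_j^\flat|\ll_kp^{1-k}$ for $k\ge1$. It depends on the lattice, so Proposition \ref{variance} does not apply to it directly. The next lemma shows that locally this dependence is harmless. This is the reason for the random coefficients in a spike.

\begin{lemma}\label{local}
Let $P\subset\PP$ be a nonrandom ball of radius at most $3p$. There is a measure $\nu$ of total mass at most $\sigma^{-\kappa}$, not depending on $L$, which dominates the conditional law of $\psi_j^\flat|_P$ modulo constants, given $L$.
\end{lemma}

\pf{Proof of Lemma \ref{local}} Consider the contribution of one earlier substep, conditioned on $L$ and on the past. For a noise its law is fixed. Among the spikes of one substep which have a term of index less than $i_j$, at most one meets $P$.

At most one such term of this spike is nonconstant on $P$. Indeed, if both indices $i$ and $i+1$ are less than $i_j$, then $r_i\ge100p$, while $\Phi_{i,x}=1$ on $B(\hat x,r_i)$ and $\Phi_{i+1,x}=0$ outside $B(\hat x,0.4r_i)$. The nonconstant term is a multiple of some $\Phi_{i',z}$ determined by the past. The law of its coefficient is at most a constant times the uniform law on $[-a_{i'-1},a_{i'-1}]$.

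Only $O(i_j)$ functions $\Phi_{i',z}$ with $i'<i_j$ have a support meeting $P$. So the conditional law of the contribution is dominated by a fixed measure of mass $\ll\log(1/\sigma)$. Let $\nu$ be the convolution of these measures over all earlier substeps, and use \eqref{few}. \done

We may restrict $\nu$ to functions which obey the above bounds for $\psi_j^\flat$. Hence, on such a ball $P$, both parts of Proposition \ref{variance} may be applied as if $\psi_j^\flat$ were independent of $L$, at the cost of a factor $\ll\sigma^{-\kappa}$.

We now estimate the effect of the three substeps. Call a function $f(\tau)$ \emph{small} if
\[ \|\chi_{[\tau_{j+1},\infty)}f\|\ll\sigma^{2\kappa}\sigma^{1/2-\sqrt\kappa},\qquad |f(\tau)|\ll\sigma^{2\kappa}\sigma^{1+\eta/4}T^d\quad(e^{\tau_{j+1}}\le T\le\sigma^{-3}). \]
If $S_{\sigma_{j+2}}[\psi_{j+1}]$ is small, then (I$_{j+1}$) and (II$_{j+1}$) hold.

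\begin{lemma}\label{correction}
The function $S_\sigma[\psi']$ is small.
\end{lemma}

\pf{Proof of Lemma \ref{correction}} With $\tilde\sigma^2=\sigma^2-\sigma_{j+1}^2$ we have
\[ S_\sigma[\psi_j]=\varphi_{\tilde\sigma}*A_j+O\left(e^{d\tau_j}e^{-(\tau-\tau_j)^2/(4\sigma^2)}\right)\qquad(\tau\ge\tau_j). \]
The error is small, since $\tau_{j+1}\ge(1+\kappa/2)\tau_j$. Also, $|\varphi_{\tilde\sigma}-\varphi_\sigma|\ll\sigma^{2\kappa}\varphi_{2\sigma}$. Since $|b_x|\le\sigma_{j+2}\le\sigma^{1+2\kappa}$, the correction changes the own parts by a total of
\[ -\sum_x\int_0^{b_x}\varphi_\sigma(\tau-\ell_{\psi_j}(x)-u)\dd u=-\varphi_\sigma*A_j+O\left(\sigma^{2\kappa}\varphi_{2\sigma}*|A_j|\right). \]
The main terms cancel, and $\sigma^{2\kappa}\varphi_{2\sigma}*|A_j|$ is small by (I$_j$) and (II$_j$).

In the side part at $x$, only the summands with $a_i\le\alpha_x$ change. By \eqref{side} and Lemma \ref{sizes} (i), the total change of the side parts has norm
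\[ \ll\sigma^{-1/2}\sum_x\alpha_x^{2+\eta}\le\sigma^{1/2} . \]
For the pointwise bound, a vector $y$ moved by the spike at $x$ contributes $\ll(T/|y|)^{d+\kappa}$. By (G4), these vectors and the change of volume together contribute $\ll\alpha_x^{2+\eta}T^{d+\kappa}$. The sum over $x$ is $\ll\sigma^{1+\eta/3}T^{d+\kappa}$. \done

\begin{lemma}\label{noise}
Outside an event of probability $\ll\sigma^\kappa$, the following hold: $\max|g_c|\le\sigma^{-\kappa}$, the function $Y=S_{\sigma_{j+2}}[\psi'']-S_\sigma[\psi']$ is small, and $\psi''$ satisfies \textup{(III$_{j+1}$)}.
\end{lemma}

\pf{Proof of Lemma \ref{noise}} The first claim is clear. Every value of $W$ is a centered Gaussian of variance $\sigma^2-\sigma_{j+2}^2$, so $Y(\tau)$ has conditional mean zero. The Gaussian Poincar\'e inequality $\operatorname{Var}F(g)\le\E|\nabla F(g)|^2$ (see \cite{BLM}) and \eqref{deriv} give
\begin{equation}\label{poincare}
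\E\|Y\|^2\le\sigma^2\sum_c\E\|D_{\sigma_{j+2}}[\psi'',\phi_{j,c}]\|^2 .
\end{equation}
Differentiating \eqref{split} with $\sigma'=\sigma_{j+2}$, we get
\[ D_{\sigma_{j+2}}[\psi'',\phi_{j,c}]=D_{\sigma_{j+2}}[\psi_j^\flat+W,\phi_{j,c}]+Q_c,\qquad Q_c(\tau)=\sum_{\pm x}\phi_{j,c}(\hat x)H_x'(\tau-h_x), \]
where $|h_x|\le1+\|W\|_\infty$. Note that $\E e^{C\|W\|_\infty}\ll_C1$.

Cut each $\phi_{j,c}$ into $\lesssim1$ pieces supported in balls of radius $p$. There are $\lesssim p^{1-d}$ pieces in all. By Lemma \ref{local} and Proposition \ref{variance} (i), each gives a mean square norm $\lesssim p^{d-1}/\sigma$. So the first terms contribute $\lesssim1/\sigma$ to the sum in \eqref{poincare}.

To estimate $Q_c$, let $\bar\alpha_x$ be the largest $a_i$ among the fine terms at $x$. Then $\bar\alpha_x\lesssim\sigma$. Lemma \ref{sizes} (i), applied to all steps so far, gives $\bar\alpha_x^{1+\eta}\le|x|^{-d/2-\kappa}$ and $\sum_x\bar\alpha_x^2|x|^{-\kappa}\le1$. The own part of $H_x'$ is a difference of two Gaussians centered near $\log|x|$, and has norm
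\[ \lesssim\bar\alpha_x\sigma^{-3/2}|x|^{-(d+\kappa)/2} . \]
The side part of $H_x'$ is the convolution of the side part for $\sigma'=\sigma_{j+3}$ with the derivative of a Gaussian. By \eqref{side} its norm is $\lesssim\bar\alpha_x^{2+\eta}\sigma^{-3/2}$, which is smaller than the previous bound by a factor $|x|^{-\kappa/2}$.

Group the vectors into dyadic ranges $X\le|x|<2X$. The support of $\phi_{j,c}$ contains the directions of $\lesssim1+X^d\delta^{d-1}$ good vectors of such a range. This follows from (G1) if $X\le1/\delta$, and by comparing volumes otherwise. Apply the Cauchy--Schwarz inequality within each range. For the own parts different ranges are almost orthogonal, and for the side parts the factor $X^{-\kappa/2}$ allows another application over the ranges. Up to a factor $e^{O(\|W\|_\infty)}$ we obtain
\[ \sum_c\|Q_c\|^2\lesssim\sigma^{-3}\sum_XX^{-d-\kappa}(1+X^d\delta^{d-1})\sum_{X\le|x|<2X}\bar\alpha_x^2\lesssim\frac{\sigma^2+\delta^{d-1}}{\sigma^3}\ll\frac1\sigma . \]
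Hence $\E\|Y\|^2\lesssim\sigma$. By Markov's inequality, $\|Y\|\le\sigma^{(1-\sqrt\kappa)/2}$ outside an event of probability $\ll\sigma^\kappa$.

For the remaining claims, divide the cells into $O(1)$ classes such that the restrictions of $W$ to the cells of one class are independent. Let $\tau\ge\tau_{j+1}$. The number of lattice vectors with $|y|\ll T$ and with direction in a given cell is
\begin{equation}\label{cell}
\ll T+T^d\delta^{d-1}\ll\sigma^{1+\eta}T^d ,
\end{equation}
because $T\ge\sigma^{-\beta}$.

Condition on $\max|g_c|\le\sigma^{-\kappa}$. This preserves independence, and changes the mean of $Y(\tau)$ by $O(\sigma^2T^d)$. The contribution of a cell to $Y(\tau)$ then varies in an interval of length
\[ I_c\ll\#\{y\in L^* : \hat y\in c,\ |\ell_{\psi_j}(y)-\tau|\le\sigma^{1-2\kappa}\}+\sigma^{1-2\kappa}\delta^{d-1}T^d . \]
We have $I_c\ll\sigma^{1+\eta}T^d$ by \eqref{cell}, and $\sum_cI_c\lesssim\sigma T^d$ by \eqref{unsmooth}. Hoeffding's inequality \cite{BLM}, applied in each class, shows that $|Y(\tau)|>\sigma^{1+\eta/3}T^d$ has probability $\ll\exp(-\sigma^{-\eta/4})$. We use this on a grid of mesh $\sigma^3$ in the range $T\le\sigma^{-3}$. Since $|Y'(\tau)|\lesssim T^d/\sigma$, it follows that $Y$ is small.

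Finally, consider an interval of length $\sigma_{j+3}/2$ starting at $\tau$, now without conditioning. By (III$_j$), there are $\gg c_1^j\sigma T^d$ good vectors with $|\ell_{\psi'}(x)-\tau|\le2\sigma$. For each of them $\ell_{\psi''}(x)$ falls in the interval with probability $\gg\sigma_{j+3}/\sigma$. So for some class of cells the expected number of such vectors in the interval is $\gg c_1^j\sigma_{j+3}T^d$, with an implied constant independent of $c_1$. By \eqref{cell}, \eqref{few} and Chernoff's inequality, the actual number is at least half of this, except with probability $\ll\exp(-\sigma^{-\eta/2})$. A union bound over a grid of such intervals with $T\ll\sigma^{-8/\kappa}$ proves (III$_{j+1}$), if $c_1$ is small enough. \done

\begin{lemma}\label{pin}
Outside an event of probability $\ll\sigma^\kappa$, the pinning changes $S_{\sigma_{j+2}}$ by a small function. It does not affect \textup{(III$_{j+1}$)}.
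\end{lemma}

\pf{Proof of Lemma \ref{pin}} The pinned vectors satisfy $|x|\ll e^{\tau_j}$. By (G1) the pinning moves no good vector with $|y|\gg e^{\tau_{j+1}}$, which proves the second claim. The own parts of the pinned vectors are small by the decay of the Gaussian. From \eqref{exponents} we have
\begin{equation}\label{sparse}
n_jp^{(d-1)/2}\lesssim\sigma^\eta,\qquad n_jp^{d-1}\le\sigma^{1+\eta} .
\end{equation}
Also $V(r_i,\sigma_{j+2},|x|)\lesssim p^{(d-1)/2}\sigma^{-1/2}$ for $i\ge i_j$, because $p\ge\sigma$.

If the pinned vector $x$ is good, then by \eqref{split} and (G3) its side part changes by $\lesssim\sigma^{1/2}p^{(d-1)/2}$ in norm. If $x$ is not good, then no fine term meets its spike. By \eqref{deriv}, the effect of this spike on the other vectors and on the volume has norm
\[ \ll\sum_{i=i_j}^{i_j+1}\int_{|b|\le2a_{i_j}}\|D^x_{\sigma_{j+2}}[\psi_j^\flat+W+b\Phi_{i,x},\Phi_{i,x}]\|\dd b . \]
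Sum this over all $x\in L^*$ with $|x|\ll e^{\tau_j}$. Apply Lemma \ref{local} and Proposition \ref{variance} (ii) on each ball $B(z,3r_i)$, $z\in Z_i$, and use the Cauchy--Schwarz inequality. The mean of the sum is then $\lesssim n_j\sigma^{1/2}p^{(d-1)/2}\lesssim\sigma^{1/2+\eta}$. So all side effects together have norm at most $\sigma^{1/2}$, outside an event of probability $\ll\sigma^{\eta/2}$.

Pointwise, an unpinned vector $y$ moved by one of these spikes contributes $\ll(T/|y|)^{d+\kappa}$, and the volume contributes $\ll n_jp^{d-1}T^d$. By Rogers' formula, the sum of $|y|^{-d-\kappa}$ over these $y$ has mean $\ll n_jp^{d-1}$. By \eqref{sparse} it is at most $\sigma^{1+\eta/2}$, outside an event of probability $\ll\sigma^{\eta/2}$. \done

By Lemmas \ref{correction}, \ref{noise} and \ref{pin}, the probability that the construction reaches step $j$ and stops there is $\ll\sigma_j^\kappa$. For a small $\sigma_1$ the sum of these probabilities is less than $1/2$. So with probability at least $1/4$ the construction never stops.

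In that case $\psi_j$ converges by \eqref{converge} to a function $\psi$ with $\|\psi\|_{C^{s_0}}\ll p_1^{s-s_0}$. Since $s_0\ge2$, the body $K_\psi$ is convex and belongs to $\mathcal K^{s_0}$. Lemma \ref{sizes} (iii) gives $v_n(\psi)=w_n$ for every $n$. By \eqref{balance}, the body $K=g^{-1}K_\psi$ satisfies \eqref{target} with respect to $\Z^d$. It is as close to $K_0$ as we wish if $\mathcal U$ and $\sigma_1$ are small. This proves Theorem \ref{prescribe}. \done

\pf{Proof of Theorem \ref{rigid}} Here $|\cdot|$ is the Euclidean norm and $e(u)=e^{2\pi iu}$. Let $F$ be the gauge of $K$, let $h$ be its support function, and put $\omega=h(1,0,\dots,0)>0$. Fix a nonzero smooth function $U\ge0$ supported in $(1,2)$, and let
\[ f(x)=U(F(x)/T)\,e(\omega F(x)),\qquad \Sigma=\sum_{x\in\Z^d}f(x) . \]
Integration by parts gives $|\Sigma|\ll1+\int_T^{2T}|R_K(t)|\dd t$. It is therefore enough to show $|\Sigma|\gg T^{(d+1)/2}$.

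Let $M=T^{1/(d-1)}$. The assumption on $s$ means that
\begin{equation}\label{threshold}
T^{d+1-s}M^{-s}=o\left(T^{(d+1)/2}\right).
\end{equation}
Let $k$ be an even Schwartz function whose Fourier transform equals $1$ for $|m|\le1$ and vanishes for $|m|\ge2$. Put $k_M(z)=M^dk(Mz)$. For $|x|\asymp T$ and $|z|\le1$, Taylor's formula and the homogeneity of $F$ show that
\[ f(x+z)\,e(-\omega\nabla F(x)\cdot z) \]
is a polynomial in $z$, of bounded degree and with bounded coefficients, plus $O(T^{1-s}|z|^s)$. The kernel $k_M(z)e(\omega\nabla F(x)\cdot z)$ reproduces the value at $0$ of any polynomial, as $\nabla F$ is bounded. Hence $f-f*k_M\ll T^{1-s}M^{-s}$ for $|x|\asymp T$, and the other $x$ are negligible. Poisson summation for $f*k_M$ and \eqref{threshold} give
\begin{equation}\label{poisson}
\Sigma=\sum_{|m|\le2M}\hat k(m/M)\hat f(m)+o\left(T^{(d+1)/2}\right).
\end{equation}

Write $x=ty$ with $y\in\partial K$, so that $\mathrm dx=t^{d-1}\dd t\dd\mu(y)$. With $G(u)=u^{d-1}U(u)$ we have
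\[ \hat f(m)=T^d\int_{\partial K}\hat G\left(T(m\cdot y-\omega)\right)\dd\mu(y) . \]
All moments of the Schwartz function $\hat G$ vanish. The finitely many $m$ with $h(m)<\omega$ contribute $O(1)$.

Let $h(m)>\omega$, and let $\alpha(v)$ be the $(d-1)$-dimensional volume of the section $K\cap\{x : m\cdot x=v|m|\}$. By the implicit function theorem, $\alpha$ is $C^s$ on a neighborhood of $\omega/|m|$, uniformly in $m$. Polar coordinates show that the density of $m\cdot y$ under $\mu$ at the point $u=v|m|$ is
\[ \frac{(d-1)\alpha(v)-v\alpha'(v)}{|m|} . \]
On this neighborhood the density is a polynomial in $u$ plus
\[ O\left(|m|^{-1-s}\left(|u-\omega|^{s}+|u-\omega|^{s-1}\right)\right). \]
The vanishing moments give $\hat f(m)\ll T^{d-s}|m|^{-1-s}$. These $m$ therefore contribute $\ll T^{d-s}(M^{d-1-s}+\log T)$ to \eqref{poisson}. This is $o(T^{(d+1)/2})$, by \eqref{threshold} and $s>\frac{d-1}2$.

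There remain the $m$ with $h(m)=\omega$, which form a finite nonempty set. Put $\gamma=\frac{d-1}2$. Since $\partial K$ is $C^2$ with positive curvature,
\[ \mu\{y : m\cdot y\ge\omega-u\}\sim c_mu^\gamma\qquad(u\to0^+) \]
with $c_m>0$. Integration by parts and dominated convergence give
\[ \frac{\hat f(m)}{T^{(d+1)/2}}\to c_m\gamma\int_0^\infty\hat G(-u)u^{\gamma-1}\dd u=c_m\,\Gamma(\gamma+1)(-2\pi i)^{-\gamma}\int_1^2G(t)t^{-\gamma}\dd t . \]
These limits are nonzero and all have the same argument. Hence \eqref{poisson} yields $|\Sigma|\gg T^{(d+1)/2}$. \done

\begin{thebibliography}{99}

\bibitem{AG} G. Aggarwal and A. Gorodnik, \emph{Lattice points in polygons: discrepancy spectrum and Hausdorff dimension}, arXiv:2612.14661.

\bibitem{Borda} B. Borda, \emph{Lattice points in algebraic cross-polytopes and simplices}, Discrete Comput. Geom. 60 (2018), 145--169.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.

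\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of Diophantine approximation: the lattice-points of a right-angled triangle}, Proc. London Math. Soc. (2) 20 (1922), 15--36; second memoir, Abh. Math. Sem. Univ. Hamburg 1 (1922), 212--249.

\bibitem{Hlawka} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I, II}, Monatsh. Math. 54 (1950), 1--36 and 81--99.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{Jarnik} V. Jarn\'{\i}k, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. 24 (1926), 500--518.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) 60 (1954), 383--396.

\bibitem{Nowak} W. G. Nowak, \emph{On the lattice rest of a convex body in $\R^s$, III}, Czechoslovak Math. J. 41 (1991), 359--367.

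\bibitem{Rogers} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.

\bibitem{Schmidt} W. M. Schmidt, \emph{A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. 95 (1960), 516--529.

\bibitem{Sk94} M. M. Skriganov, \emph{Constructions of uniform distributions in terms of geometry of numbers}, St. Petersburg Math. J. 6 (1995), 635--664.

\bibitem{Sk98} M. M. Skriganov, \emph{Ergodic theory on $\mathrm{SL}(n)$, Diophantine approximations and anomalies in the lattice point problem}, Invent. Math. 132 (1998), 1--72.

\bibitem{Sk26} M. M. Skriganov, \emph{Integer points in a simplex and related Diophantine problems: Hardy--Littlewood asymptotics in higher dimensions}, arXiv:2605.14446.

\bibitem{SS} A. Str\"ombergsson and A. S\"odergren, \emph{On a mean value formula for multiple sums over a lattice and its dual}, arXiv:2211.05454.

\end{thebibliography}

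\end{document}
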